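# Quantum riffles and local shuffles: Two limit shapes and a universal law

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Hopf square of the quantized shuffle algebra defines a $q$-analog of riffle shuffling, whose analysis was left open by Diaconis, Pang and Ram. For every fixed $q\neq1$ we prove cutoff at a time of order $n^3\log n$ and find the limit shape. It is Gaussian for $q<1$ and is given by a Bessel function for $q>1$. Both results come from a theorem that recovers the law of the whole deck from the motion of one card. The same theorem gives cutoff, with a universal formula for the distance to uniformity, for all local shuffles on boxes and tori of any dimension. Reversibility, monotonicity and translation invariance are not required.

## 1 Introduction

Coproduct followed by product in the shuffle algebra is the Gilbert–Shannon–Reeds riffle. Diaconis, Pang and Ram [DPR, Section 6] showed that quantizing the algebra gives the following *$q$-riffle*. Cut off $j$ cards, $0\le j\le n$, and interleave the two packets. Each pair (cut, interleaving) has probability proportional to $q^{\mathrm{inv}}$, where inv counts inversions. They left the analysis of this chain open.

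For $q=1$ the cutoff is at $\frac32\log_2n$ [BD]. For $q\ne1$ the Hopf-algebraic diagonalization is unavailable, and the chain is not reversible. This paper treats every fixed $q\ne1$. Write $d(t)$ for the total variation distance to uniformity after $t$ steps. The two limit shapes are
$$\mathsf G(\theta)=2\Phi(\theta/2)-1,\qquad \mathsf B(\theta)=\frac12\int_0^\infty\big|e^{-\theta^2/2}I_0(\theta\rho)-1\big|\,\rho e^{-\rho^2/2}\,d\rho ,$$
where $\Phi$ is the normal distribution function and $I_0(x)=\frac1{2\pi}\int_0^{2\pi}e^{x\cos\omega}d\omega$.

**Example 1.1 (The $q$-riffle, $q<1$).** Let $S(q)=\sum_{m\ge1}m^2q^m/(1-q^m)$. Theorem 4.2 shows that, for each real $u$,
$$d\Big(\frac{n^3}{\pi^2S(q)}\big(\tfrac12\log n+u\big)\Big)\longrightarrow \mathsf G(e^{-u}).$$

**Example 1.2 (The $q$-riffle, $q>1$).** Now the deck is cut near the middle and the packets almost change places. Corollary 5.2 shows that
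$$d\Big(\frac{n^3}{2\pi^2v_n}\big(\tfrac12\log n+u\big)\Big)\longrightarrow \mathsf B(\sqrt2\,e^{-u}).$$
Here $v_n$ is the variance of the displacement of a card, not counting cuts, between two visits to the top. It has a positive limit along even $n$, and another along odd $n$.

The first example is an instance of a general law. Place $n=N^d$ cards on a box or torus, and at each step apply a random permutation of a small region. The permutations are arbitrary, and their probabilities may vary from place to place, provided they locally generate the symmetric group. Let $P$ be the transition matrix of one card and $J$ the matrix with all entries $1/n$. Theorem 4.1 states that
$$\sup_{t\ge0}\Big|\,d(t)-\mathsf G\big(\sqrt n\,\|P^t-J\|_{\mathrm{HS}}\big)\Big|\longrightarrow0. \tag{1.1}$$
Moreover there is a cutoff at $(\frac12+o(1))T\log n$, with window $O(T)$, where $T$ is the relaxation time of one card.

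The proof divides the sites into blocks and counts how many cards have gone from each block to each other block. The decrease of entropy forces this table to contain all the remaining information in the deck. It also makes the law of the table smooth enough for a martingale central limit theorem to hold in total variation.

Section 2 collects background. Section 3 proves the general theorem. Section 4 treats local shuffles and $q<1$, and Section 5 treats $q>1$. Section 6 gives further examples and the limits of the results.

Some history. The time $\frac12T\log n$ is the one suggested by Wilson's eigenfunction lower bound [W1, W2]. Lacoin [La] proved the matching upper bound for adjacent transpositions using monotonicity, and Nam and Nestoridi [NN] treated a systematic scan. Recently Defant [De] proved cutoff for adjacent transpositions on a cycle, and Hermon, Kozma and Salez [HKS] proved it for the exclusion process on tori and other graphs. Jiang proved cutoff for the overhand shuffle [J1] and, with a Gaussian profile, for the Rudvalis shuffle [J2]. These results concern particular moves and do not apply to the $q$-riffle.

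Block tables, together with gradients on both labels and positions, are used in [J1] to prove an $L^1$ inequality. Splitting entropy into a coarse and a fine part is the two-scale method of hydrodynamic limits; see [GOVW]. Our central limit argument is Lindeberg's replacement method.

## 2 Background

### 2.1 Decks

Fix $d$, and let $V=\{1,\dots,N\}^d$ and $n=N^d$. An *edge* $e$ is a pair of nearest neighbors in $V$, and $s_e$ is the corresponding transposition. A deck is a permutation $\sigma$ of $V$, with card $i$ at site $\sigma i$. A move $g$ turns $\sigma$ into $g\sigma$. The uniform measure is $U$. Constants $c,C>0$ do not depend on $n$, and times are rounded to integers without comment.

Identify $g$ with the matrix having $g(y,x)=1$ when $gx=y$. For matrices, $\|\cdot\|$ is the Hilbert–Schmidt norm, and $\|\nabla M\|^2=\frac12\sum_e\|s_eM-M\|^2$. If $A$ and $A'$ have zero row and column sums, direct computation gives
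$$\mathbb E_U\Big[\sum_iA(\sigma i,i)\sum_iA'(\sigma i,i)\Big]=\frac{\langle A,A'\rangle}{n-1}. \tag{2.1}$$

### 2.2 Entropy and Dirichlet forms

For densities $f,f'$ with respect to $U$, let $H(f|f')=\mathbb E_Uf\log(f/f')$ and $H(f)=H(f|1)$. With norms in $L^2(U)$ and $L^1(U)$,
$$H(f|f')\ge\|\sqrt f-\sqrt{f'}\|^2\ge\tfrac14\|f-f'\|_1^2,$$
and the middle term is jointly convex. Put $gf(\sigma)=f(g^{-1}\sigma)$, $f^*(\sigma)=f(\sigma^{-1})$, and
$$h_{xy}(f)=\|(x\,y)\sqrt f-\sqrt f\|,\qquad \mathcal D(f)=\sum_eh_e(f)^2 .$$
The triangle inequality gives $h_{xy}\le2\sum_eh_e$, summed along any path from $x$ to $y$. Use paths that correct one coordinate at a time. For a sub-box $D$ with sides between $\ell$ and $2\ell$, Cauchy–Schwarz gives
$$\sum_{x,y\in D}h_{xy}^2\le C|D|\ell^2\sum_{e\subset D}h_e^2,\qquad \max_{x,y\in V}h_{xy}^2\le CN\mathcal D. \tag{2.2}$$

We use the logarithmic Sobolev inequality for random transpositions [DS, LY]: every density on $S_m$ satisfies
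$$H(f)\le \frac{C\log m}{m}\sum_{x,y}h_{xy}(f)^2. \tag{2.3}$$

Finally, let $g$ be a random permutation, $f'=\mathbb E\,gf$ and $M'=\mathbb E\,gM$. Then
$$H(f)-H(f')=\mathbb E H(gf|f')\ge\mathbb E\|g\sqrt f-\sqrt{f'}\|^2,\qquad \|M\|^2-\|M'\|^2=\mathbb E\|gM-M'\|^2. \tag{2.4}$$

### 2.3 The $q$-riffle

An interleaving with cut $j$ corresponds to a partition $\lambda$ with at most $j$ parts, each at most $n-j$. The card at $j+1-i$ moves down by $\lambda_i$, and the card at $j+i$ moves up by $\lambda_i'$, where $\lambda'$ is the conjugate partition. The pair $(j,\lambda)$ has probability $q^{|\lambda|}/z_n$, with $z_n=\sum_j\binom nj_q$.

The identity arises from all $n+1$ cuts, as in the Hopf square and in the cut-and-drop description in [DPR]. Their display (6.1) counts it once, which changes only the holding probability.

## 3 Theory

### 3.1 Statement

To cover $q>1$, the law of a step must be allowed to be random. An *environment* is a stationary sequence $\mu_1,\mu_2,\dots$ of random probability measures on the permutations of $V$. Given the environment, let $g_s\sim\mu_s$ be independent, and put $\sigma_t=g_t\cdots g_1$.

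Let $f_t$ be the conditional density of $\sigma_t$. Let $M_{r,t}$ be the conditional mean of the matrix $g_t\cdots g_{r+1}-J$, and let $M_t=M_{0,t}$. Averaging over the environment, set
$$\mathcal H_t=\mathbb EH(f_t),\qquad \mathcal M_t=\mathbb E\|M_t\|^2,\qquad\mathcal G_t=\mathbb E\|\nabla M_t\|^2 .$$
These three quantities and $\mathbb E\mathcal D(f_t)$ are nonincreasing in $t$. For the first two use (2.4). For the others, note that $f_t$ is an average of right translates of the density of $g_t\cdots g_2$, and likewise for $M_t$. The functionals $\mathcal D$ and $\|\nabla\cdot\|^2$ are convex and right invariant, so stationarity applies.

**Theorem 3.1 (One card determines the deck).** *Let $cnN^2\le T\le CnN^2$. Suppose that each $g_s$ moves at most $L=n^{o(1)}$ sites. Suppose that for each $\eta>0$, uniformly in $\eta T\log n\le t\le T\log n$,*
$$\mathbb E\mathcal D(f_t)+\mathbb E\mathcal D(f_t^*)\le n^{o(1)}N^{-2}\mathcal H_{t-T}+n^{-10}, \tag{3.1}$$
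$$\mathcal M_t\le n^{o(1)}e^{-2t/T}. \tag{3.2}$$
*Let $t=(\frac12+o(1))T\log n$. Let $A$ be a deterministic matrix with zero row and column sums such that*
$$n\|A\|^2\to\theta^2<\infty,\qquad n\,\mathbb E\|M_t-A\|^2\to0,\qquad n\|\nabla A\|^2+n\|\nabla A^{\mathsf T}\|^2\le n^{o(1)}N^{-2}. \tag{3.3}$$
*Put $W(\sigma)=n\sum_iA(\sigma i,i)$. If $\sigma$ is uniform and independent of the environment, then $W(\sigma)\Rightarrow N(0,\theta^2)$ and*
$$f_t(\sigma)-e^{W(\sigma)-\theta^2/2}\to0\quad\text{in probability.}$$

*Remark.* The variables $f_t(\sigma)$ are nonnegative, have mean one, and converge in law to a variable of mean one. Hence they are uniformly integrable, and $\frac12\mathbb E\|f_t-1\|_1\to\mathsf G(\theta)$.

The proof occupies the rest of this section.

### 3.2 Tables

Fix a small $\delta>0$. Put $k=\lceil n^\delta\rceil$ and $K=k^d$. Write $a\lesssim b$ if $a\le n^{C\delta}b$ for large $n$, with $C$ depending only on $d$.

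Divide $V$ into boxes $V_1,\dots,V_K$ with sides $\lfloor N/k\rfloor$ or $\lceil N/k\rceil$. Let $B$ be the matrix that averages over each box. The *table* of $\sigma$ is
$$X_{ab}=\#\{i\in V_b:\sigma i\in V_a\},$$
and its mean under $U$ is $x_{ab}=|V_a||V_b|/n$.

Choose an orthonormal basis $\phi_1,\dots,\phi_{K-1}$ of the vectors that have sum zero and are constant on boxes. Then $\|\phi_a\|_\infty^2\le CK/n$. The table is an affine function of the vector $Y\in\mathbb R^{(K-1)^2}$ with entries
$$Y_{ab}=\sqrt{n-1}\sum_i\phi_a(\sigma i)\phi_b(i),\qquad\text{and}\qquad |Y|^2=\frac{n-1}n\sum_{a,b}\frac{(X_{ab}-x_{ab})^2}{x_{ab}} .$$
By (2.1), $Y$ has mean zero and identity covariance under $U$. Write $\bar f=\mathbb E_U[f\mid X]$.

**Lemma 3.2.** *For every density $f$,*
$$H(f|\bar f)\le C(N/k)^2\log n\,\big(\mathcal D(f)+\mathcal D(f^*)\big),\qquad H(\bar f)\le2\,\mathbb E_f|Y|^2+CK^2\log n .$$

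*Proof.* Let $\mathsf L$ and $\mathsf R$ average over left and right multiplication by $\prod_aS_{V_a}$. The double cosets of this group are the level sets of $X$, so $\bar f=\mathsf{LR}f$. Therefore
$$H(f|\bar f)=H(f|\mathsf Lf)+H(\mathsf Lf|\mathsf{LR}f)\le H(f|\mathsf Lf)+H(f|\mathsf Rf).$$
On each coset, tensorize entropy over the boxes and apply (2.3) and (2.2). This bounds the first term. Inversion gives the second.

Next, a table has uniform probability $p_0(X)=\prod_a|V_a|!^2/(n!\prod_{a,b}X_{ab}!)$, and $H(\bar f)\le-\mathbb E_f\log p_0(X)$. By Stirling's formula,
$$-\log p_0(X)\le\sum_{a,b} X_{ab}\log\frac{X_{ab}}{x_{ab}}+CK^2\log n .$$
Now use $\log z\le z-1$. ∎

To control $Y(\sigma_t)$, fix $t$ and the environment. Put
$$u_{a,s}(x)=\mathbb E\,\phi_a(g_t\cdots g_{s+1}x),\qquad Y^s_{ab}=\sqrt{n-1}\sum_iu_{a,s}(\sigma_si)\phi_b(i).$$
Then $Y^s$ is a martingale ending at $Y(\sigma_t)$. Its mean $\mathbf m$ satisfies $|\mathbf m|^2=(n-1)\|BM_tB\|^2$, and its increments have norm $\lesssim n^{-1/2}$. The conditional covariance of the $s$th increment is $C_s(\sigma_{s-1})$, where
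$$C_s(\sigma)_{ab,a'b'}=(n-1)\sum_{x,y}c_s^{aa'}(x,y)\,\phi_b(\sigma^{-1}x)\phi_{b'}(\sigma^{-1}y) \tag{3.4}$$
and $c_s^{aa'}(x,y)=\mathrm{Cov}\big(u_{a,s}(g_sx),u_{a',s}(g_sy)\big)$.

Let $\nu_s=\sum_a(\|u_{a,s}\|^2-\|u_{a,s-1}\|^2)$. If $g,g'$ are independent copies of $g_s$, the vector $u_{a,s}\circ g-u_{a,s}\circ g'$ has at most $2L$ nonzero entries. Its expected squared norm is at most $2\nu_s$. Cauchy–Schwarz and telescoping give
$$\sum_{x,y}|c_s^{aa'}(x,y)|\le2L\nu_s,\qquad\sum_{s\le r}\nu_s\le\sum_a\|u_{a,r}\|^2\le\min\big(K,\|M_{r,t}\|^2\big). \tag{3.5}$$
Thus $\operatorname{tr}C_s\le CK^3L\nu_s$, and
$$\mathbb E_{f_t}|Y|^2\le n\|M_t\|^2+CK^4L. \tag{3.6}$$

### 3.3 The table contains the remaining information

We have $H(f)=H(f|\bar f)+H(\bar f)$. For $\frac16T\log n\le t\le T\log n$, Lemma 3.2, (3.1), (3.2) and (3.6) therefore give
$$\mathcal H_t\le n^{o(1)}(ne^{-2t/T}+K^4)+n^{-\delta}\mathcal H_{t-T}.$$
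Iterate $\lceil2/\delta\rceil$ times and finish with $\mathcal H\le\log n!$. Since $\delta$ was arbitrary,
$$\mathcal H_t\le n^{o(1)}(1+ne^{-2t/T})\qquad\text{for }\tfrac15T\log n\le t\le T\log n. \tag{3.7}$$

From now on $t$ is the time in the theorem. Put $\alpha=1/(4d)$ and $r=t-\alpha T\log n$, so that $N=n^{4\alpha}$. By (3.1) and (3.7),
$$\mathbb E\mathcal D(f_t)+\mathbb E\mathcal D(f^*_t)\le n^{o(1)}N^{-2},\qquad \mathbb E\mathcal D(f_r)\le n^{2\alpha+o(1)}N^{-2}.$$
The Poincaré inequality in the boxes gives $\|BAB-A\|\le C(N/k)(\|\nabla A\|+\|\nabla A^{\mathsf T}\|)$. Apply Lemma 3.2, (2.2), (3.2), (3.3) and Markov's inequality. With probability $1-o(1)$, the environment satisfies
$$\|f_t-\bar f_t\|_1=o(1),\qquad n\|M_t-A\|^2+n\|BM_tB-A\|^2=o(1), \tag{3.8}$$
$$\sum_{x,y}h_{xy}(f_t)^2\lesssim n,\qquad\max_{x,y}h_{xy}(f_r)\lesssim n^{-\alpha},\qquad\|M_{r,t}\|\lesssim n^{-\alpha}. \tag{3.9}$$

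Fix such an environment. Conjugates of transpositions are transpositions, so convexity shows that $\max_{x,y}h_{xy}(f_s)$ is nonincreasing in $s$. The middle bound in (3.9) thus holds at all times $s\ge r$.

### 3.4 A central limit theorem

Let $\Gamma,\Gamma'$ be independent standard Gaussian vectors in $\mathbb R^{(K-1)^2}$, and let $\varepsilon=n^{-\alpha/4}$. Write $\mathrm{TV}$ for the distance between the laws of two random vectors.

**Lemma 3.3.** *For $Y=Y(\sigma_t)$,*
$$\mathrm{TV}(Y+\varepsilon\Gamma',\ \mathbf m+\Gamma+\varepsilon\Gamma')\lesssim n^{-\alpha/4}.$$
*The same holds under $U$, with $\mathbf m$ replaced by $0$.*

*Proof.* For a Borel set $S$, let $F(y)=\mathbb P(y+\varepsilon\Gamma'\in S)$. Its directional derivatives of order at most three are bounded by $C\varepsilon^{-3}$. Put $\bar C_s=\mathbb E_UC_s$. Let $F_s$ be $F$ convolved with the centered Gaussian law of covariance $\sum_{s<s'\le t}\bar C_{s'}$.

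Running the martingale from a uniform deck shows that $I-\sum_{r<s\le t}\bar C_s$ is the covariance of $Y^r$ under $U$. Its trace is at most $K\|M_{r,t}\|^2$. For the actual deck, (3.5) gives $\mathbb E|Y^r-\mathbf m|^2\lesssim\|M_{r,t}\|^2$. Hence
$$|\mathbb EF_r(Y^r)-\mathbb EF(\mathbf m+\Gamma)|\lesssim\varepsilon^{-3}n^{-\alpha}.$$

For $s>r$, Taylor's formula shows that $\mathbb EF_s(Y^s)-\mathbb EF_{s-1}(Y^{s-1})$ equals
$$\tfrac12\,\mathbb E\big\langle\operatorname{Hess}F_s(Y^{s-1}),\,C_s(\sigma_{s-1})-\bar C_s\big\rangle \tag{3.10}$$
up to an error $\lesssim\varepsilon^{-3}n^{-1/2}\nu_s$.

Consider one term of (3.4). Let $\psi(\sigma)=(n-1)\phi_b(\sigma^{-1}x)\phi_{b'}(\sigma^{-1}y)$. Let $\chi(\sigma)$ be the corresponding entry of the Hessian, as a function of $\sigma=\sigma_{s-1}$. Take an independent random permutation $\pi$, a product of at most two transpositions, such that $(\pi^{-1}x,\pi^{-1}y)$ is distributed as the image of $(x,y)$ under a uniform permutation. Three facts hold:

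- The laws of $\pi\sigma$ and $\sigma$ differ by $\lesssim n^{-\alpha}$, by (3.9).
- $|\chi(\pi\sigma)-\chi(\sigma)|\lesssim\varepsilon^{-3}n^{-1/2}$.
- For fixed $\sigma$, the mean of $\psi(\pi\sigma)$ is $\mathbb E_U\psi$.

Together they give $|\mathbb E\chi(\psi-\mathbb E_U\psi)|\lesssim\varepsilon^{-3}n^{-\alpha}$. By (3.5), the absolute value of (3.10) is $\lesssim\varepsilon^{-3}n^{-\alpha}\nu_s$. Sum over $s$. For a uniform initial deck the same proof applies, with all $h_{xy}$ equal to zero. ∎

### 3.5 Removing the smoothing

The tables lie in an affine lattice. It has a basis indexed by $a,b<K$: the vector $w$ adds $1$ in cells $ab$ and $KK$ and subtracts $1$ in cells $aK$ and $Kb$.

**Lemma 3.4.** *Under both $f_t$ and $U$, each basis vector satisfies $\mathrm{TV}(X,X+w)\lesssim n^{-1/2}$.*

*Proof.* Let $f$ be $f_t$ or $1$, and let $p=\bar fp_0$ be the law of $X$. Call $X$ *good* if all its entries are at least half their uniform means. We have $\mathbb E_f|Y|^2\lesssim1$, so the other tables have probability $\lesssim1/n$.

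The functional $\sum_{x,y}h_{xy}^2$ is convex and invariant under left and right translation. Its value at $\bar f$ is therefore $\lesssim n$, by (3.9). At least $X_{aK}X_{Kb}$ transpositions change the table $X$ into $X+w$. Hence
$$\sum_{X\text{ good}}p_0(X)\Big(\sqrt{\bar f(X+w)}-\sqrt{\bar f(X)}\Big)^2\lesssim\frac1n .$$
For good $X$, the ratio
$$\rho=\frac{p_0(X+w)}{p_0(X)}=\frac{X_{aK}X_{Kb}}{(X_{ab}+1)(X_{KK}+1)}$$
satisfies $\rho\lesssim1$ and $|\rho-1|\lesssim n^{-1/2}(1+|Y|)$. It follows that
$$\sum_{X\text{ good}}\Big(\sqrt{p(X+w)}-\sqrt{p(X)}\Big)^2\lesssim\frac1n.$$
Now apply Cauchy–Schwarz to $\sum_X(p(X)-p(X+w))_+$. ∎

*Proof of Theorem 3.1.* Add to $X$ an independent uniform point of the parallelepiped spanned by the lattice basis. Let $\tilde Y$ be the corresponding value of $Y$. Then $|\tilde Y-Y|\lesssim n^{-1/2}$.

For real $\beta$, shifting the perturbed table by $\beta w$ changes its law by at most $|\beta|\,\mathrm{TV}(X,X+w)$. A shift of $\tilde Y$ by $z$ has lattice coordinates $\lesssim\sqrt n|z|$. So Lemma 3.4 gives $\mathrm{TV}(\tilde Y,\tilde Y+z)\lesssim|z|$. Consequently
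$$\mathrm{TV}(\tilde Y,\tilde Y+\varepsilon\Gamma')\lesssim\varepsilon,\qquad \mathrm{TV}(\tilde Y+\varepsilon\Gamma',Y+\varepsilon\Gamma')\lesssim\frac{n^{-1/2}}{\varepsilon},\qquad\mathrm{TV}(\Gamma+\varepsilon\Gamma',\Gamma)\lesssim\varepsilon .$$
Take $\delta$ small in terms of $d$. By Lemma 3.3, $\tilde Y$ is within $o(1)$ of $\mathbf m+\Gamma$ under $f_t$, and within $o(1)$ of $\Gamma$ under $U$.

The likelihood ratio of these two laws of $\tilde Y$ is $\bar f_t$. That of the two Gaussian laws is $l(y)=e^{\langle\mathbf m,y\rangle-|\mathbf m|^2/2}$. Thus, for each fixed $R$,
$$\mathbb E_U\big[\,|\bar f_t-l(\tilde Y)|\,;\ l(\tilde Y)\le R\,\big]\le(1+R)\,o(1).$$
Since $l(\tilde Y)$ is tight, $\bar f_t-l(\tilde Y)\to0$ in probability. By (3.8) we may replace $\bar f_t$ by $f_t$, and $|\mathbf m|\to\theta$. Finally,
$$\langle\mathbf m,Y\rangle=(n-1)\sum_i(BM_tB)(\sigma i,i),$$
which differs from $W$ by $o(1)$ in $L^2(U)$, by (2.1) and (3.8). ∎

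## 4 Local shuffles and the $q$-riffle for $q<1$

### 4.1 The universal law

Give $V$ the graph distance of either the box or the torus. Let $\operatorname{diam}g$ be the diameter of the set of sites moved by $g$. A sequence of probability measures $\mu=\mu^{(n)}$ is a *local shuffle* if the following hold with fixed constants.

- **(L1)** For all $x\in V$ and $R\ge0$, $\ \mu\{g:gx\ne x,\ \operatorname{diam}g\ge R\}\le Ce^{-cR}/n$.
- **(L2)** $\mu(\mathrm{id})\ge c$. Each $s_e$ is a product of at most $C$ permutations, each having probability at least $c/n$ and moving only sites within distance $C$ of $e$.

Put $P=\sum_g\mu(g)g$ and $Q=P-J$. Define $T$ by letting $e^{-1/T}$ be the spectral radius of $Q$.

**Theorem 4.1.** *Every local shuffle satisfies (1.1), and $T\asymp nN^2$. There is a cutoff at $(\frac12+o(1))T\log n$, with window $O(T)$.*

**Theorem 4.2.** *For $0<q<1$, the $q$-riffle has the limit stated in Example 1.1.*

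### 4.2 One card

Let $v,v'$ be vectors in a unitary representation of the symmetric group, and let $g\sim\mu$. Then (L2) gives
$$\sum_e\|s_ev-v\|^2\le Cn\,\mathbb E\|gv-v\|^2\le C'n\,\mathbb E\|gv-v'\|^2. \tag{4.1}$$
The first inequality holds because each nontrivial move occurs in boundedly many of the products. The second uses $\mu(\mathrm{id})\ge c$.

The matrix $P$ need not be normal, so its eigenvalues do not automatically control its powers. The next proposition shows that here they do.

**Proposition 4.3.** *We have $T\asymp nN^2$ and $\|Q\|_{\mathrm{op}}\le e^{-c/T}$. For $t\ge T$,*
$$e^{-t/T}\le\|Q^t\|\le\exp\big(-t/T+C(t/T)^{2/3}\big).$$

*Proof.* By (2.4) and (4.1), $\|Pv\|^2\le\|v\|^2-(c/n)\|\nabla v\|^2$. Compare with the Neumann Laplacian of the box by the min-max principle. The singular values of $P$ satisfy
$$s_j\le\exp\big(-cj^{2/d}/(nN^2)\big),\qquad 0\le j<n. \tag{4.2}$$
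Those of $Q$ are $s_1,\dots,s_{n-1}$ and $0$. In particular $T\le CnN^2$. We also use the inequalities of Weyl and Horn [HJ, Section 3.3]: a matrix $R$ with eigenvalues $a_j$ satisfies $\sum|a_j|^t\le\sum s_j(R)^t$ and $\|R^t\|^2\le\sum s_j(R)^{2t}$.

*Lower bound on $T$.* Let $m$ be a large constant, $\ell=\lfloor N/m\rfloor$ and $t_0=n\ell^2$. Let $P_D$ be the restriction of $P$ to a cube $D$ of side $\ell$, and let $\rho$ exceed its Perron root. There is a function $h$, positive on $D$ and zero elsewhere, with $\mathbb Eh(gx)\le\rho h(x)$ on $D$. Let $\phi(x)$ be the distance from $x$ to $\mathbb Z^d\setminus D$. Then
$$(1-\rho)\sum_x\phi(x)^2\le\mathbb E\sum_{x\in D}\phi(x)^2\Big(1-\frac{h(gx)}{h(x)}\Big).$$

We claim that a cycle of $g$ of length $p$ contributes at most $4pR^2$, where $R=\operatorname{diam}g$. Let $\phi_0$ be the minimum of $\phi$ on the cycle. If $\phi_0\le R$, then $\phi\le2R$ there and the claim is clear. Otherwise the cycle lies in $D$, and the ratios $h(gx)/h(x)$ have product one. The contribution is then at most $p$ times the difference between the arithmetic and geometric means of $\phi^2$. Since $\log\phi^2$ varies by at most $2R/\phi_0$, Hoeffding's lemma bounds this difference by $(2\phi_0)^2R^2/(2\phi_0^2)=2R^2$.

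By (L1), the right side above is at most $C|D|/n$. Also $\sum\phi^2\ge c\ell^2|D|$. So the Perron root of $P_D$ is at least $1-C/t_0$.

The proof of (4.2) applies to $P_D$, with $\ell$ in place of $N$. Hence the eigenvalues $a_j$ of $P_D^{t_0}$ satisfy $\sum|a_j|\le C_1$, and its Perron root satisfies $a_0\ge c_1$. These constants do not depend on $m$.

At most $2C_1/c_1$ eigenvalues have modulus at least $a_0/2$. The others contribute at most $a_0^p/2$ to $\sum|a_j|^p$ once $p\ge p_1$, for a constant $p_1\ge2$. By Dirichlet's approximation theorem, some $p$ between $p_1$ and a constant $p_2$ makes $\operatorname{Re}a_j^p\ge0$ for all the large eigenvalues. For this $p$,
$$\operatorname{tr}P_D^{pt_0}\ge c_1^{p_2}/2.$$

Among $m^d$ disjoint cubes, one value of $p$ serves at least $m^d/p_2$. All entries of $P$ are nonnegative, so $\operatorname{tr}P^{pt_0}\ge2$ if $m$ is large enough. Therefore
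$$1\le\operatorname{tr}Q^{pt_0}\le e^{-t_0/T}\sum_js_j^{t_0}\le Ce^{-t_0/T},$$
and $T\ge cnN^2$.

*Powers.* The lower bound on $\|Q^t\|$ is immediate. For the upper bound we follow the argument for Gil's inequality [Gi]. Write $Q^{\lceil T\rceil}$ in Schur form, as a diagonal matrix of operator norm $\rho=e^{-\lceil T\rceil/T}$ plus a strictly upper triangular matrix $R$. By (4.2), $\|R\|\le\|Q^{\lceil T\rceil}\|\le C$.

If $r_x$ is the norm of row $x$ of $R$, then $|Rv(x)|^2\le r_x^2\sum_{y>x}|v(y)|^2$. Iterating, a product of $j$ copies of $R$, interspersed with diagonal contractions, has operator norm at most $\|R\|^j/\sqrt{j!}$. Hence
$$\|Q^{p\lceil T\rceil}\|_{\mathrm{op}}\le\rho^p\sum_j\frac{(Cp)^j}{j!^{3/2}}\le\rho^pe^{C'p^{2/3}}.$$
One more factor $Q^{\lceil T\rceil}$ converts this into a Hilbert–Schmidt bound. ∎

### 4.3 Proofs of the theorems

*Proof of Theorem 4.1.* Replace moves of diameter greater than $\log^2n$ by the identity. Up to time $T\log n$, this changes the law of the deck, and $P^t$, by less than any power of $1/n$. Each step now moves $n^{o(1)}$ sites. We apply Theorem 3.1 with a constant environment.

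Proposition 4.3 gives (3.2). By (2.4) and (4.1), $\mathcal D(f_s)\le Cn(\mathcal H_s-\mathcal H_{s+1})$, and likewise for $M_s$. Sum over $T$ steps and use monotonicity:
$$\mathcal D(f_t)\le CN^{-2}\mathcal H_{t-T},\qquad\mathcal G_t\le CN^{-2}\mathcal M_{t-T}.$$
The law of $g^{-1}$ is also a local shuffle, so the same bounds hold for $f_t^*$ and $M_t^{\mathsf T}$. This proves (3.1).

Put $\theta_t=\sqrt n\|P^t-J\|$. If $\theta_t\to\theta\in(0,\infty)$, then $t=(\frac12+o(1))T\log n$ by Proposition 4.3. Condition (3.3) holds with $A=M_t$, so $d(t)\to\mathsf G(\theta)$.

Both $d(t)$ and $\theta_t$ are nonincreasing. Also $\theta_{t+1}\ge(1-C/n)\theta_t$, because (L1) gives $\|P-I\|_{\mathrm{op}}\le C/n$. So every positive value of $\theta$ is attained in the limit, and monotonicity gives (1.1). The window is $O(T)$ since $\theta_{t+s}\le e^{-cs/T}\theta_t$. ∎

*Proof of Theorem 4.2.* Let $\mathcal Z=\sum_\lambda q^{|\lambda|}$, summed over all partitions. Then $z_n=n\mathcal Z+O(1)$. The move $(j,\lambda)$ affects only sites within $|\lambda|$ of the cut, and $\lambda=(1)$ is an adjacent transposition. So (L1) and (L2) hold with $d=1$. It remains to evaluate $\|Q^t\|$.

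Ignoring the ends of the deck, a card moves by $m\ge1$ in a given direction with probability
$$p_m=\frac1{z_n}\sum_\lambda q^{|\lambda|}\#\{i:\lambda_i=m\}=\frac{\mathcal Z}{z_n}\,\frac{q^m}{1-q^m}.$$
Let $P_0$ be this symmetric walk, reflected at $\frac12$ and $n+\frac12$. Its nonconstant eigenvectors and their eigenvalues are
$$\varphi_k(x)=\sqrt{2/n}\,\cos\frac{\pi k(x-\frac12)}n,\qquad\beta_k=1-2\sum_mp_m\Big(1-\cos\frac{\pi km}n\Big).$$
For fixed $k$, we have $1-\beta_k=\pi^2k^2S(q)n^{-3}(1+O(1/n))$.

Let $b(x)=\min(x,n+1-x)$. The matrix $R=P-P_0$ has zero row and column sums. Only moves reaching past an end of the deck contribute to it, so
$$|R(y,x)|\le Cn^{-1}e^{-c(b(x)+|x-y|)}.$$
The cosines are flat at the ends:
$$|\varphi_k(y)-\varphi_k(x)|\le Ck^2n^{-5/2}(b(x)+|x-y|)^2.$$
Thus $\|R\varphi_k\|+\|R^{\mathsf T}\varphi_k\|\le Ck^2n^{-7/2}$.

On the orthogonal complement of $\varphi_1,\dots,\varphi_m$, (4.1) gives $\|Qv\|\le(1-cm^2n^{-3})\|v\|$. Fix $m$ so that this factor is at most $\beta_2$. Then $Q$ is within $O(n^{-7/2})$, in operator norm, of the direct sum of $\mathrm{diag}(\beta_1,\dots,\beta_m)$ and a block of norm at most $\beta_2$. For $t\asymp n^3\log n$ it follows that
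$$\|Q^t-\beta_1^t\varphi_1\varphi_1^{\mathsf T}\|_{\mathrm{op}}\le(\beta_1+Cn^{-7/2})^t-\beta_1^t+\beta_2^t=o(\beta_1^t).$$
Multiply by $Q^{n^3}$. This matrix has bounded Hilbert–Schmidt norm and satisfies $\varphi_1^{\mathsf T}Q^{n^3}=\beta_1^{n^3}\varphi_1^{\mathsf T}+o(1)$. We obtain $\|Q^t\|\sim\beta_1^t$, and (1.1) finishes the proof. ∎

## 5 A moving hand and the $q$-riffle for $q>1$

### 5.1 The model

Number the positions by $\mathbb Z_n$, with $0$ on top. Write $|x|$ for the cyclic distance to $0$, and $\mathsf r_j$ for the rotation $x\mapsto x+j$. Gradients now include all $n$ edges of the cycle. Put $L=\lceil\log^2n\rceil$.

A *moving-hand shuffle* has steps $\mathsf r_{-\xi}\gamma$, where $\gamma$ and $\xi$ are independent and satisfy the following.

- **(M1)** $\gamma$ permutes $\{-L,\dots,L\}$, and moves a site outside $[-R,R]$ with probability at most $Ce^{-cR}$. The identity and the transposition $(-1\ \,0)$ each have probability at least $c$.
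- **(M2)** For some $j\in\mathbb Z_n$, the values $\xi=j$ and $\xi=j+1$ each have probability at least $c$, and $\mathbb E|\xi-j|^2\le C$.

The position of one card is the chain $R_s=\gamma_s(R_{s-1})-\xi_s$. Let $\tau$ be the first positive time at which it is $0$, and set
$$D=\sum_{s=1}^{\tau}\big(\gamma_s(R_{s-1})-R_{s-1}\big),\qquad v_n=\mathbb E_0D^2,\qquad T=\frac{n^3}{2\pi^2v_n}.$$
The summands of $D$ are read as integers between $-2L$ and $2L$.

**Theorem 5.1.** *For every moving-hand shuffle, $c\le v_n\le C$, and*
$$d\big(T(\tfrac12\log n+u)\big)\to\mathsf B(\sqrt2e^{-u}).$$

**Corollary 5.2.** *For $q>1$, the $q$-riffle has the limit stated in Example 1.2.*

For the proofs, hold the circle of cards still and move the hand. Let $Z_0$ be uniform, and put
$$Z_s=Z_{s-1}+\xi_s,\qquad g_s=\mathsf r_{Z_{s-1}}\gamma_s\,\mathsf r_{-Z_{s-1}}.$$
The path $Z$ is a stationary environment. Given $Z_0=0$, the actual deck is $\mathsf r_{-Z_t}\sigma_t$.

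### 5.2 The Dirichlet form

Let $\Pi$ be the transition matrix of $R$, of $Z$, or of the time reversal of either. It is doubly stochastic, and any two neighbors have a common successor of probability at least $c$. Hence $\langle v,(I-\Pi)v\rangle\ge c\|\nabla v\|^2$.

Let $\tau_a$ be the first positive time at $a$. For $y,w\ne a$, let $G_a(y,w)$ be the expected number of visits to $w$ before $\tau_a$, starting from $y$. Take $v=G_a(\cdot,w)$, with $v(a)=0$. Then
$$v(w)=\langle v,(I-\Pi)v\rangle\ge c\,v(w)^2/|w-a|.$$
Combining this with the same bound for the reversed chain, and with $\mathbb E_a\tau_a=n$, gives
$$G_a(y,w)\le C\min(|w-a|,|y-a|),\qquad\mathbb E_y\tau_a\le Cn(1+|y-a|). \tag{5.1}$$
By the Markov property, $\tau_a/n^2$ has uniformly exponential tails.

**Lemma 5.3.** *Let $w_0=n^2L$. For $w_0\le a\le b\le n^4$,*
$$\sum_{a<t\le b}\mathcal G_t\le n^{1+o(1)}\mathcal M_{a-w_0}+n^{-20}.$$
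*The same holds with $\mathcal H$ in place of $\mathcal M$, and $\mathbb E\mathcal D(f_t)$ or $\mathbb E\mathcal D(f_t^*)$ in place of $\mathcal G_t$.*

*Proof.* Let $v_s$ be $M_s$ or $\sqrt{f_s}$. Let $\Delta_s$ be the corresponding drop in $\|M_s\|^2$ or $H(f_s)$ at step $s$. Put $d_e(s)=\|s_ev_s-v_s\|$. Say that $e=\{x-1,x\}$ is *near* at step $s$ if $|Z_{s-1}-x|\le L+1$, and *tried* if $Z_{s-1}=x$.

By (2.4) and (M1), $\|v_s-v_{s-1}\|\le C\sqrt{\Delta_s}$. If $e$ is tried, then also $\|v_s-s_ev_{s-1}\|\le C\sqrt{\Delta_s}$. So there are three cases.

- If $e$ is tried, then $d_e(s)\le C\sqrt{\Delta_s}$.
- If $e$ is near, then $d_e(s)\le d_e(s-1)+C\sqrt{\Delta_s}$.
- Otherwise $s_e$ commutes with $g_s$, and $d_e(s)\le d_e(s-1)$ by convexity.

Apply (5.1) to the hand run backward from time $t$. The expected number of near steps before a try is at most $CL^2$, from any start. So, outside an event of probability $Cne^{-cL}$, every edge was tried in the last $w_0$ steps and has been near at most $L^3$ times since. In that case Cauchy–Schwarz gives
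$$\sum_ed_e(t)^2\le CL^3\sum_{0\le i<w_0}\Delta_{t-i}N_i .$$
Here $N_i$ counts the edges that are near at step $t-i$ and are not tried in the next $i$ steps. On the exceptional event, use $\sum_ed_e(t)^2\le Cn$.

The variable $N_i$ depends only on increments of the hand after $Z_{t-i-1}$, so it is independent of $\Delta_{t-i}$. Its mean does not depend on $t$, and
$$\sum_i\mathbb EN_i\le\sum_{|x|\le L+1}\mathbb E_0\tau_x\le CnL^2.$$
Take expectations and sum over $t$; the drops telescope. For $f_t^*$, note that $\sigma_t^{-1}$ is the process built in the same way from $\gamma^{-1}$ and $-\xi$. ∎

By monotonicity,
$$\mathcal G_t\le n^{1+o(1)}\mathcal M_{t-w}/w+n^{-20}\qquad(2w_0\le w\le t\le n^4), \tag{5.2}$$
and likewise for entropy. The next lemma shows that $T\asymp n^3$, so taking $w=T$ gives (3.1).

### 5.3 One card, given the hand

Put $m=\lceil n^{1/20}\rceil$, and write $\kappa=2\pi k/n$.

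**Lemma 5.4.** *We have $c\le v_n\le C$. For $1\le|k|\le m$ there are a complex number $b_k$ and a function $u_k$ on $\mathbb Z_n$, with*
$$b_k=\frac{k^2}T\big(1+O(|k|n^{-1/2})\big),\qquad\|u_k-1\|_\infty\le Ck^2/n,$$
*such that $\psi_k(x,z)=n^{-1/2}e^{\mathrm i\kappa x}u_k(x-z)$ is an eigenfunction of the chain $(\sigma_si,Z_s)$ with eigenvalue $e^{-b_k}$.*

*Proof.* By (5.1) and (M1), for each $p\geq1$ and every starting point $y$,
$$\mathbb E_y\sum_{s\le\tau}|\gamma_s(R_{s-1})-R_{s-1}|^p\le C_p\sum_w(1+|w|)e^{-c|w|}\le C_p'.$$
Expanding powers and using the Markov property, every moment of $D$ is bounded. An excursion from $0$ visits each site once on average, so $\mathbb E_0D=\sum_w\mathbb E(\gamma w-w)=0$.

Consider the first steps $(\gamma,\xi)=(\mathrm{id},j+1)$ and $((-1\ \,0),j)$. They lead from $0$ to the same site, with different displacements. Hence $v_n\ge c$.

For complex $|b|\le\kappa^2v_n/n$, put $u(y)=\mathbb E_ye^{b\tau+\mathrm i\kappa D}$. Then $|u-1|\le C(|b|n^2+|\kappa|)\le Ck^2/n$. The Markov property gives
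$$\mathbb E_0\tau^2e^{2|b|\tau}\le C\,\mathbb E_0\tau\cdot\max_y\mathbb E_y\tau e^{3|b|\tau}\le Cn^3.$$
By Taylor's formula and Cauchy–Schwarz,
$$u(0)-1=bn-\tfrac12\kappa^2v_n+O\big(|\kappa|^3+|b|^2n^3+|b\kappa|n^{3/2}\big).$$
The error is $O(\kappa^2|k|n^{-1/2})$. Rouché's theorem gives a solution $b=b_k$ of $u(0)=1$, of the stated form. For this $b$, conditioning on the first step yields
$$u(y)=e^{b}\,\mathbb E\big[e^{\mathrm i\kappa(\gamma y-y)}u(\gamma y-\xi)\big]$$
for all $y$. This is the eigenfunction equation. ∎

**Proposition 5.5.** *Condition (3.2) holds. Let $A_t(x,i)=\frac2ne^{-t/T}\cos\frac{2\pi(x-i)}n$. If $t/T\to\infty$ and $t\le T\log n$, then*
$$\mathbb E\|M_t-A_t\|^2=o(e^{-2t/T}).$$

*Proof.* Define the row vectors
$$\hat M_s^k=n^{-1/2}\sum_xe^{\mathrm i\kappa x}M_s(x,\cdot),\qquad F_s^k=\sum_x\psi_k(x,Z_s)M_s(x,\cdot).$$
We have $|\hat M_s^k|\le\|M_s\|_{\mathrm{op}}\le1$ and $|F_s^k-\hat M_s^k|\le Ck^2n^{-1}\|M_s\|_{\mathrm{op}}$. By Parseval, the frequencies $|k|>p$ contribute at most $C(n/p)^2\mathcal G_s$ to $\mathcal M_s$.

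Take $s_0=n^{5/2}$ and $p=\sqrt n$. Then (5.2) and $\mathcal M_0\le n$ give $\mathcal M_{s_0}\le n^{1/2+o(1)}$. Taking $p=m$ instead gives
$$\mathcal M_t\le3\sum_{1\le|k|\le m}\mathbb E|F_t^k|^2+C(n/m)^2\mathcal G_t. \tag{5.3}$$

By Lemma 5.4, $e^{b_ks}F_s^k$ is a martingale for the filtration of $Z$. The matrix $M_s$ is determined by $Z_0,\dots,Z_{s-1}$, so the only new randomness in $F_s^k$ is $Z_s$. Changing $Z_s$ from $z$ to $z+1$ changes $F_s^k$ by
$$n^{-1/2}\sum_x\big(u_k(x-z)-1\big)\big[e^{\mathrm i\kappa(x+1)}M_s(x+1,\cdot)-e^{\mathrm i\kappa x}M_s(x,\cdot)\big].$$
Since $\|M_s\|\le Cn\|\nabla M_s\|$, this has norm at most $C|k|^3n^{-1}\|\nabla M_s\|$. By (M2), the conditional variance of $F_s^k$ has mean at most $Ck^6n^{-2}\mathcal G_s$.

Put $a_t=e^{2t/T}\mathcal M_t$, $\Lambda=1+\max_{s_0\le t\le T\log n}a_t$ and $s_1=2s_0$. Applying Lemma 5.3 on intervals of length $T$ gives
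$$\sum_{s_1<s\le T\log n}e^{2s/T}\mathcal G_s\le n^{1+o(1)}\Lambda.$$
By orthogonality of martingale increments, for $s_1\le t\le T\log n$,
$$\mathbb E\big|F_t^k-e^{-b_k(t-s_1)}F_{s_1}^k\big|^2\le k^6n^{-1+o(1)}\Lambda e^{-2t/T}. \tag{5.4}$$
Insert (5.4) and (5.2) into (5.3). For $t\ge2T$,
$$a_t\le C+m^7n^{-1+o(1)}\Lambda+n^{-1/20}a_{t-T}. \tag{5.5}$$
For $s_0\le t\le2T$ we have $a_t\le n^{1/2+o(1)}$. So (5.5) gives $\Lambda\le n^{1/2+o(1)}$, and its middle term is $o(1)$. Iterating (5.5) then gives $a_t\le C$ for $t\ge30T$, which proves (3.2).

Now let $t/T\to\infty$. By (5.2) and (5.4), the frequencies $|k|\ge2$ together contribute $o(e^{-2t/T})$ to $\mathcal M_t$. For $k=\pm1$, the vector $F_0^k$ is within $o(1)$ of the unit vector $(n^{-1/2}e^{\mathrm i\kappa i})_i$, and $|F^k_{s_1}|\le1+o(1)$. The martingale property gives
$$\mathbb E|F_{s_1}^k-e^{-b_ks_1}F_0^k|^2=\mathbb E|F^k_{s_1}|^2-|e^{-b_ks_1}|^2\,\mathbb E|F_0^k|^2=o(1).$$
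Combine this with (5.4) and invert the Fourier transform. ∎

### 5.4 Forgetting the hand

*Proof of Theorem 5.1.* Let $t=T(\frac12\log n+u)$. Theorem 3.1 applies with $A=A_t$ and $\theta=\sqrt2e^{-u}$. Here
$$W=\theta\operatorname{Re}\zeta,\qquad\zeta(\sigma)=\sqrt{2/n}\sum_xe^{2\pi\mathrm i(\sigma x-x)/n}.$$
Under $U$, the real part of $\zeta$ is asymptotically standard normal. The law of $\zeta$ is invariant under multiplication by $n$th roots of unity. So $\zeta$ converges to a standard Gaussian vector in the plane.

Conjugation by a rotation preserves $W$, so the conclusion of Theorem 3.1 also holds given $Z_0=0$. By uniform integrability, $f_t$ is approximated in $L^1$ by $\min(R,e^{W-\theta^2/2})$, with an error that vanishes as $n\to\infty$ and then $R\to\infty$.

The density of the actual deck at $\sigma$ is $\mathbb Ef_t(\mathsf r_{Z_t}\sigma)$, and $\zeta(\mathsf r_z\sigma)=e^{2\pi\mathrm iz/n}\zeta(\sigma)$. By (M2), $|\mathbb Ee^{\mathrm i\kappa\xi}|\le1-ck^2/n^2$ for $|k|\le n/2$. Hence $Z_t$ is within $o(1)$ of uniform. Averaging over the rotation replaces $e^{\theta\operatorname{Re}\zeta}$ by $I_0(\theta|\zeta|)$. Since $|\zeta|$ has limiting density $\rho e^{-\rho^2/2}$, we obtain $d(t)\to\mathsf B(\theta)$. ∎

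*Proof of Corollary 5.2.* Given the cut $j$, the interleaving with the most inversions is $\mathsf r_{-j}$. Every interleaving has the form $\mathsf r_{-j}\gamma_\lambda$, where $\lambda$ fits in an $(n-j)\times j$ rectangle. Here $\gamma_\lambda$ moves $-i$ forward by $\lambda_i$ and moves $i-1$ back by $\lambda_i'$. This interleaving has $j(n-j)-|\lambda|$ inversions.

Up to an error $Ce^{-cL}$ per step, we may therefore take $\xi=j$ and $\lambda$ independent. Their weights are $q^{-(j-n/2)^2}$ and $q^{-|\lambda|}$, with $|\lambda|\le L$. This is a moving-hand shuffle, and Theorem 5.1 applies.

It remains to show that $v_n$ converges along each parity. The law of $(\gamma,\xi-n/2)$ converges along each parity. Over any fixed number of steps from $0$, the card is near $n/2$ at odd times, and $R_{2s}$ converges to an irreducible chain on $\mathbb Z$. The increments of this chain from $y$ have uniformly exponential tails, mean $O(e^{-c|y|})$, and variance bounded below. Thus $|y|^{1/2}$ is superharmonic outside a finite set, and the chain is recurrent. So $D$ converges in law. Its fourth moment is bounded, and hence $v_n$ converges. ∎

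## 6 Examples and counter-examples

**Example 6.1 (Arbitrary local rules).** Take any finite set of finitely supported permutations of $\mathbb Z^d$. Suppose that their translates inside some cube of side at least two generate the symmetric group of that cube. Give each translate inside $V$ any probability between $c/n$ and $C/n$, with total at most $\frac12$, and otherwise do nothing. Theorem 4.1 applies. This covers reversing or cycling packets of bounded length, with arbitrary disorder in the rates.

**Example 6.2 (Cuts break the law).** Locality cannot be dropped from Theorem 4.1. In a moving-hand shuffle, (M2) shows that the one-card matrix of the actual deck satisfies $\|P-J\|_{\mathrm{op}}\le1-c/n^2$. Formula (1.1) would predict mixing within $O(n^2\log n)$ steps, whereas the true order is $n^3\log n$. The cuts hide the phase of $\zeta$ but leave its modulus visible. This also changes the tail of the limit shape: as $\theta\to0$,
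$$\mathsf B(\theta)\sim\frac{\theta^2}{2e},\qquad \mathsf G(\theta)\sim\frac{\theta}{\sqrt{2\pi}}.$$

Two cases of the quantum shuffle are not treated here. One is $q\to1$ as $n\to\infty$, where the mixing time must pass from order $n^3\log n$ to order $\log n$. The other is the version in [DPR] whose weights depend on the labels of the cards, which is no longer a random walk on a group.
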